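\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{teo}{Theorem}
\newcommand{\Qp}{{\bf Q}_p}
\newcommand{\Zp}{{\bf Z}_p}
\newcommand{\Cp}{{\bf C}_p}
\newcommand{\BdR}{B_{\rm dR}^+}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\begin{document}
\title{Normalized Traces and the Galois Theory of $\BdR$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the closure of an arbitrary algebraic extension $K$ of $\Qp$ in Fontaine's ring $\BdR$. The field $K$ fails to be dense in the ring of $G_K$-invariants exactly when it has infinite conductor and the normalized trace onto one of its ramification subfields is continuous. In that case the closure is an explicitly given subfield of the completion of $K$. It follows that density modulo the square of the maximal ideal implies density in $(\BdR)^{G_K}$. A Galois extension fails to be dense if and only if its ramification groups are eventually isomorphic to $\Zp$. For a $p$-adic Lie extension this means that the inertia group has dimension one.
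\end{abstract}

\section{Introduction}

By the theorem of Ax, Sen and Tate [A, T], every algebraic extension $K$ of $\Qp$ is dense in the field of invariants of its absolute Galois group $G_K$ in $\Cp$. The field $\Cp$ is the first of the Banach algebras $B_m=\BdR/I^m$, where $I$ is the maximal ideal of Fontaine's ring $\BdR=\varprojlim B_m$ [F]. Colmez [C] proved that $\overline{\bf Q}_p$ is dense in $\BdR$. This leads to the problem, studied by Iovita and Zaharescu [IZ], of finding the fields $K$ which are dense in
\[
B_m(K)=B_m^{G_K}\qquad\mbox{or in}\qquad(\BdR)^{G_K}.
\]

It was shown in [IZ] that fields of finite conductor are dense in all these rings. For the remaining fields, which are deeply ramified in the sense of Coates and Greenberg [CG], density was translated into conditions on Colmez's higher K\"ahler differentials, to be verified level by level. These results were extended by Ohkubo [O]. The known examples go both ways: the cyclotomic and Kummer towers are not dense in $B_2(K)$, while certain Lubin--Tate towers are (see [IZ, C, P2]). The paper [IZ] closes with open problems on this theory. Ponsinet [P2] has recently drawn attention to them by proving that density gives a precise answer to the question of [CG] about Bloch--Kato groups over $K$. To our knowledge it has not been decided whether density depends on $m\ge2$, nor which $p$-adic Lie extensions are dense.

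Our approach comes from the work of Kochubei [K] on analysis over an infinite extension $K=\bigcup K_n$. There each $K_n$ is identified with its dual by the trace, so that the dual of $K$ becomes the projective limit of the $K_n$ under normalized traces. The inverse differents cut out a compact subgroup $S$ of this limit, which carries the Gaussian measure of [K]. It is remarked in [K] that $S\cap K$ may be zero. This happens precisely when the normalized trace from $K$ to the base field is discontinuous. (Continuous normalized traces go back to Tate [T].)

In this paper we extend that duality from $K_n$ to its infinitesimal thickenings. A functional on $B_m(K)$ which annihilates $K$ then becomes, at each finite level, an approximate solution of a differential equation of order $m-1$, and can be studied by integration by parts. The outcome is a relative form of the alternative noticed in [K]. If $K$ is deeply ramified and none of the normalized traces onto its ramification subfields is continuous, then $K$ is dense in $(\BdR)^{G_K}$ (Theorems 1 and 3). If one of them is continuous, then $K$ is not dense even in $B_2(K)$, and its closure is described by the rate at which the normalized traces converge to the identity (Theorem 2). The alternative can also be read off from the Eisenstein polynomials of the fields $K_n$.

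For Galois extensions the criterion becomes a condition on the ramification groups alone (Theorem 4). It shows, for example, that every $p$-adic Lie extension whose inertia group has dimension at least two is dense in $(\BdR)^{G_K}$.

\section{Normalized Traces and Ramification}

1. Let $v$ be the valuation on $\Cp$ with $v(p)=1$, and put $|x|=p^{-v(x)}$. We write $O_M$ for the ring of integers of a field $M$. Let $G^u$, $u>0$, be the ramification subgroups of $\Gal(\overline{\bf Q}_p/\Qp)$ in the upper numbering [S]. They are closed normal pro-$p$ subgroups with trivial intersection, and they act trivially on unramified extensions. For an algebraic extension $M$ of $\Qp$, denote by $M^{(u)}$ the subfield of elements fixed by $G^u$.

For $x\in\overline{\bf Q}_p$ let $T^ux$ be the arithmetic mean of the finite orbit $G^ux$. If $x$ lies in a finite extension $M$ of $\Qp$ then, since $G^u$ is normal,
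\[
T^ux=\frac1{[M:M^{(u)}]}\Tr_{M/M^{(u)}}(x).
\]
Thus $T^u$ is the normalized trace from $K$ onto $K^{(u)}$. We have $T^uT^w=T^wT^u=T^u$ for $w\ge u$, and $T^u\gamma=T^u$ for $\gamma\in G^u$.

Write $K$ as the union of an increasing sequence of finite extensions $K_n$ of $\Qp$, and let $d_n$ be the valuation of the different of $K_n/\Qp$. The field $K$ has {\it finite conductor} if $K=K^{(u)}$ for some $u$, and is {\it deeply ramified} otherwise. In the second case $d_n\to\infty$, the completion $\widehat K$ is perfectoid, and for each finite extension $K'/K$ the trace maps the maximal ideal of $O_{K'}$ onto that of $O_K$ ([CG], Sect. 2; [GR], Sect. 6.6).

The notation $a\ll b$, or $a=O(b)$, means an inequality whose constant may depend on $p$, $m$ and on data fixed in advance, but not on the finite extension under consideration.

2. Let $M$ be a finite extension of $\Qp$, $E$ its maximal unramified subfield, and $W=O_E$. Choose a prime element $\pi$ of $M$, with Eisenstein polynomial
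\[
P=\sum_{i=0}^ea_iX^i\in W[X].
\]
The different of $M$ has valuation $d=v(P'(\pi))$. When $M=K_n$ these objects receive the index $n$.

For $f\in E[X]$ let $\|f\|$ be the largest absolute value of a coefficient. This norm is multiplicative, and the quotient and remainder of $f$ on division by a power of $P$ have norm at most $\|f\|$. If $\deg f<e$, then the nonzero terms of $f(\pi)$ have distinct valuations, so that
\begin{equation}
|f(\pi)|\le\|f\|\le p|f(\pi)|.
\end{equation}

Write $P(\pi+Y)=\sum_{j\ge1}c_jY^j$, where $c_j=\sum_i\binom ija_i\pi^{i-j}$, and put
\begin{equation}
\phi(r)=\min_j\,(v(c_j)+jr)=\sum_{P(\pi')=0}\min\{r,v(\pi'-\pi)\},\qquad r\ge0.
\end{equation}
This is the Herbrand function up to normalization. Define $r(u)$ by $\phi(r(u))=u+1$. By Herbrand's theorem, the orbit $G^u\pi$ consists of the roots $\pi'$ with $v(\pi'-\pi)\ge r(u)$. See [S], Chapter IV, and the appendix of [D] for extensions which are not Galois.

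The cardinality $N(u)=[M:M^{(u)}]$ of this orbit is a power of $p$. It is the largest $j$ at which the minimum in (2) is attained for $r=r(u)$. Let $\delta(u)$ be the valuation of the different of $M^{(u)}/\Qp$. By transitivity of the different, $\delta(u)$ is the sum of $v(\pi'-\pi)$ over the roots outside the orbit. Hence
\begin{equation}
\delta(u)=u+1-N(u)r(u)=v(c_{N(u)}).
\end{equation}

\begin{prop}
(a) The operator norm of $T^u$ on $M$ satisfies
\[
N(u)p^{\delta(u)-d}\le\|T^u|_M\|\le p^2N(u)p^{\delta(u)-d}.
\]
(b) $0\le\delta(u)\le\min\{d,u+1\}$. If $N(u)>1$ then $\delta(u)\ge u-3$.\newline
(c) If $w\ge u$ then $N(w)p^{\delta(w)}\le pN(u)p^{\delta(u)}$.
\end{prop}

{\it Proof.} For a finite extension $M'/M''$ of $p$-adic fields whose different has valuation $d'$, the ideal $\Tr_{M'/M''}(O_{M'})$ has valuation in $(d'-1,d']$ ([S], Chapter III, Proposition 7). Applied to $M/M^{(u)}$ this gives (a). Applied to $M^{(w)}/M^{(u)}$ and to the trace of $1$, it gives $v(N(u)/N(w))>\delta(w)-\delta(u)-1$, which proves (c).

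The first part of (b) follows from (3) and the inclusion $M^{(u)}\subset M$. Let $N=N(u)>1$ and $r=r(u)$. There is an $i\ge N$ with $v(\binom iNa_i)\le v(c_N)$. By Kummer's rule, $v(\binom i{p^t})$ is the number of consecutive zero digits of $i$ in base $p$ beginning at position $t$. Therefore $v(\binom i{N/p})\le v(\binom iN)+1$. The nonzero terms of $c_{N/p}$ have distinct valuations, so $v(c_{N/p})\le v(c_N)+2$. Since $v(c_N)+Nr\le v(c_{N/p})+Nr/p$, we obtain $Nr\le2p/(p-1)\le4$, and (3) finishes the proof. $\Box$

3. Continuity of the normalized traces is related to the following quantity:
\begin{equation}
\kappa_n=\max_{1\le i\le e_n}\ \min\left\{|a_{n,i}|,\ p^{d_n}|i\,a_{n,i}|\right\}.
\end{equation}
It is small when every term of $P_n$ is either small itself or contributes little to $P_n'(\pi_n)$.

\begin{prop}
If none of the maps $T^u$ is continuous on $K$, then $\kappa_n\to0$.
\end{prop}

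{\it Proof.} Suppose that $\kappa_n\ge p^{-b}$ for some $b\ge0$ and infinitely many $n$. Take such an $n$ and omit it from the notation. There is an $i$ with $v(a_i)\le b$ and $v(ia_i)\le d+b$. Put $j=p^{v(i)}$, so that $j\le p^{d+b}$. The number $\binom ij$ is a unit, whence $v(c_j)\le b+1$.

Let $u=2b+1$ and $r=r(u)$. By (2), $2b+2\le b+1+jr$, while $N(u)r\le2b+2$ by (3). Hence $N(u)\le2j\le2p^{d+b}$. By Proposition 1 the norms of $T^u$ on these fields $K_n$ have a common bound. As their union is $K$, the map $T^u$ is continuous on $K$. $\Box$

\section{Approximate Differentiation and Duality}

1. Keeping the notation of Sect. 2.2, define an $E$-linear operator on $M$ by
\[
\Delta(f(\pi))=f'(\pi)/P'(\pi),\qquad f\in E[X],\ \deg f<e.
\]
Its norm is large when $d$ is large, but its failure to be a derivation stays bounded.

\begin{prop}
(a) $\Tr_{M/\Qp}(\Delta x)=0$ for all $x\in M$.\newline
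(b) For $f\in E[X]$ of any degree, $|\Delta(f(\pi))-f'(\pi)/P'(\pi)|\le\|f\|$.\newline
(c) $|\Delta(xy)-x\Delta y-y\Delta x|\le p^2|xy|$ for all $x,y\in M$.\newline
(d) If $\kappa_n\to0$, there are $y_n\in K_n$ with $y_n\to0$ and $\Delta_ny_n\to1$.
\end{prop}

{\it Proof.} Part (a) is Euler's identity $\Tr_{M/E}(\pi^i/P'(\pi))=0$ for $0\le i\le e-2$. If $f=f_0+Pg$ with $\deg f_0<e$, then the difference in (b) equals $-g(\pi)$. Part (c) follows from (b) and (1).

For (d), assume $\kappa_n<1$, and let $f$ be the sum of the terms $a_iX^i$ of $P_n$ with $i\ge1$ and $|a_i|\le\kappa_n$. Then $\deg f<e_n$, and the other terms satisfy $|ia_i|\le\kappa_np^{-d_n}$. So $y_n=f(\pi_n)$ has $|y_n|\le\kappa_n$ and $|\Delta_ny_n-1|\le\kappa_n$. $\Box$

2. Consider the algebra $R_m=E[X]/(P^m)$ with the quotient norm. By Hensel's lemma the evaluation $f\mapsto f(\pi)$ has a unique $E$-algebra section $\iota:M\to R_m$. Every $f\in R_m$ has a unique expansion
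\[
f=\sum_{j<m}\iota([f]_j)P^j,\qquad[f]_j\in M,\quad[f]_0=f(\pi).
\]

Let $s$ be the integer part of $d$. Then $P'=p^sQ$ with $Q\in W[X]$ and $|Q(\pi)|>1/p$. Thus $p\in(Q,P)$ and $p^m\in(Q,P^m)$ in $W[X]$, which shows that
\begin{equation}
\|Q^{-1}\|\le p^m\quad\mbox{in }R_m.
\end{equation}
The derivation ${\cal D}=(P')^{-1}d/dX:R_m\to R_{m-1}$ vanishes on $\iota(M)$ and takes $P$ to $1$. Hence $[{\cal D}f]_{j-1}=j[f]_j$, and the kernel of $\cal D$ is $\iota(M)$. It follows that for a polynomial $f$
\[
\iota(f(\pi))=\sum_{j<m}\frac{(-P)^j}{j!}{\cal D}^jf,
\]
because the right side is killed by $\cal D$ and equals $f$ modulo $P$. If $f\in W[X]$ then ${\cal D}^jf\in p^{-sj}Q^{-2j}W[X]$. By (1) and (5) we obtain
\begin{equation}
\|\iota(x)\|\ll p^{(m-1)d}|x|,\qquad x\in M.
\end{equation}

Put $\sigma=p^{-s}\Tr_{M/\Qp}$. Then $\sigma(O_M)\subset\Zp$, so $|\sigma(x)|\le p|x|$. The description of the group $S$ in [K] amounts to saying that a functional on $K$ which is integral on $O_K$ has the form $x\mapsto\sigma_n(t_nx)$ on $K_n$, with a bounded sequence $t_n\in K_n$. We need a version of this for $R_m$.

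\begin{prop}
Let $m\ge2$, and let $\ell:R_m\to\Qp$ be a $\Qp$-linear map which is integral on $W[X]/(P^m)$ and vanishes on $\iota(M)$. There are $z_0,\ldots,z_{m-1}\in M$ with $|z_0|\le p^m$ and $z_{m-1}=0$ such that
\begin{equation}
\ell(P^{m-1}\iota(x))=\sigma(z_0x),\qquad x\in M,
\end{equation}
\begin{equation}
|\Delta z_j-z_{j+1}|\ll\max\{1,|z_1|,\ldots,|z_j|\},\qquad0\le j\le m-2.
\end{equation}
\end{prop}

{\it Proof.} For $b,f\in W[X]/(P^m)$, the number $\sigma([Q^{-1}bf]_{m-1})$ is obtained by applying $\Tr_{E/\Qp}$ to the sum of the residues of $bf\,dX/P^m$ at the roots of $P$. This sum is the coefficient of $X^{me-1}$ in the remainder of $bf$ modulo $P^m$. We thus have a perfect $\Zp$-bilinear pairing on $W[X]/(P^m)$. By (5),
\[
\ell(f)=\sigma([b_0f]_{m-1})
\]
for some $b_0\in R_m$ with $\|b_0\|\le p^m$. This gives (7) with $z_0=b_0(\pi)$. The vanishing of $\ell$ on $\iota(M)$ means that $[b_0]_{m-1}=0$.

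We construct inductively $b_j\in R_{m-j}$ with $[b_j]_{m-j-1}=0$, and put $z_j=b_j(\pi)$. In particular $z_{m-1}=0$. Given $b_j$ with $j\le m-2$, write $b_j=f+Pg$, where $f$ is a polynomial of degree less than $e$, $g\in R_{m-j-1}$, and $\|g\|\le\|b_j\|$. Put
\[
b_{j+1}={\cal D}f+(m-j-1)g\in R_{m-j-1}.
\]
Then $[b_{j+1}]_{m-j-2}=(m-j-1)[b_j]_{m-j-1}=0$, and evaluation at $\pi$ gives
\[
|z_{j+1}-\Delta z_j|\le\|b_j\|.
\]
By (1) and (5), $\|{\cal D}f\|\le p^{s+m+1}|f'(\pi)|\le p^{m+1}|\Delta z_j|$. Consequently
\[
\|b_{j+1}\|\ll\max\{\|b_j\|,|z_{j+1}|\}.
\]
Induction on $j$ now yields (8). $\Box$

3. From here to the end of Sect. 4 the field $K$ is deeply ramified. After discarding finitely many $K_n$ we may assume that $e_n\ge2$.

We recall some standard facts [F, FF]. Let $A=A_{\inf}(\widehat K)$. This is a local subring of $(\BdR)^{G_K}$ containing every $W_n$. Fontaine's map $\theta:A\to O_{\widehat K}$ is surjective. Its kernel is generated by an element $\xi$, which also generates $I$. The image of $\xi$ in the Witt ring of the residue field of $K$ has valuation one. Applying the Ax--Sen--Tate theorem to the quotients $\xi^jB_m/\xi^{j+1}B_m$, one finds that
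\[
B_m(K)=(A/\xi^m)[1/p].
\]
The topology is given by the norm $\|\cdot\|_m$ with values in $p^{\bf Z}\cup\{0\}$ and unit ball $A/\xi^m$. We have $\|\xi b\|_m=\|b\|_{m-1}$ and $|\theta(b)|\le\|b\|_1\le p|\theta(b)|$.

For a finite extension $M\subset K$ choose $\Pi\in A$ with $\theta(\Pi)=\pi$. The substitution $X\mapsto\Pi$ defines a homomorphism $R_m\to B_m(K)$ which does not increase norms. By uniqueness in Hensel's lemma it takes $\iota(x)$ to $x$. Thus (6) gives
\begin{equation}
\|x\|_m\ll p^{(m-1)d}|x|,\qquad x\in M.
\end{equation}

Put $\xi_n=P_n(\Pi_n)\in\xi A$. In the Witt ring of the residue field, the image of $\Pi_n$ is divisible by $p$. Since $P_n$ is Eisenstein of degree at least two, the image of $\xi_n$ has valuation one. Hence $\xi_n/\xi$ is a unit of $A$.

\begin{prop}
(a) For $M=K_n$ and $f\in R_m$ we have $\|f\|\le p^m\|f(\Pi_n)\|_m$.\newline
(b) For each $x\in K$ the sequence $\Delta_nx$, defined for large $n$, is bounded.\newline
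(c) Fix $\nu$. There are $g_n\in O_{K_n}$, $n\ge\nu$, such that the sequence $\Delta_ng_n$ is bounded and $|\theta(\xi_\nu/\xi_n)-g_n|\le p^{-d_\nu}$.
\end{prop}

{\it Proof.} (a) Write $f=f_0+P_nf_1$ with $\deg f_0<e_n$. By (1), $\|f_0\|\le p\|f(\Pi_n)\|_m$. Hence $\|f_1(\Pi_n)\|_{m-1}=\|\xi_nf_1(\Pi_n)\|_m\le p\|f(\Pi_n)\|_m$, and we use induction on $m$.

(b), (c) Write $\pi_\nu=U(\pi_n)$ with $U\in W_n[X]$ and $\deg U<e_n$. Then $P_\nu(U)=P_nH$ for some $H\in W_n[X]$. Put $g_n=H(\pi_n)$. We have $\Pi_\nu=U(\Pi_n)+\xi_nb$ with $b\in A$, so
\[
\theta(\xi_\nu/\xi_n)=g_n+P_\nu'(\pi_\nu)\theta(b).
\]
This proves the inequality in (c). Next consider the identity
\[
P_\nu'(U)U'=P_n'H+P_nH'.
\]
At $\pi_n$ it gives $|U'(\pi_n)|\le p^{d_\nu-d_n}$. Thus $|\Delta_n\pi_\nu|\le p^{d_\nu}$. As $\nu$ is arbitrary, (b) follows from Proposition 3(c) and the $E_n$-linearity of $\Delta_n$. By (1), $\|U'\|\le p^{1+d_\nu-d_n}$ and $\|P_n'\|\le p^{1-d_n}$. Therefore
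\[
\|H'\|=\|P_nH'\|\le p^{1+d_\nu-d_n},
\]
and Proposition 3(b) shows that $|\Delta_ng_n|\le p^{1+d_\nu}$. $\Box$

\section{The Closure of an Infinite Extension}

1. We first treat the case of density. The argument imitates an elementary fact about differential fields of characteristic zero: if some power of the derivation kills $z$, then either $z$ is constant or $z$ is a polynomial, with constant coefficients, in an element of derivative one.

\begin{teo}
If $K$ is deeply ramified and $\kappa_n\to0$, then $K$ is dense in $B_m(K)$ for every $m$.
\end{teo}

{\it Proof.} For $m=1$ this is clear. Let $m\ge2$, and let $\ell$ be a continuous $\Qp$-linear functional on $B_m(K)$ which vanishes on $K$. By the Hahn--Banach theorem and induction on $m$, it suffices to show that $\ell$ vanishes on $\xi^{m-1}B_m(K)$. We may assume that $\ell(A/\xi^m)\subset\Zp$. An element $\xi^{m-1}b$ of $B_m(K)$ depends only on $x=\theta(b)\in\widehat K$, and will be written $\xi^{m-1}x$.

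For each $n$, apply Proposition 4 to the pullback of $\ell$ to the algebra $R_m$ of $K_n$. We obtain $z_0,\ldots,z_{m-1}\in K_n$, depending on $n$, with
\begin{equation}
\ell(\xi_n^{m-1}x)=\sigma_n(z_0x),\qquad x\in K_n.
\end{equation}
Put $D=\max\{1,|z_1|,|z_2|^{1/2},\ldots,|z_{m-1}|^{1/(m-1)}\}$. Then
\begin{equation}
|z_j|\ll D^j,\qquad\Delta z_j=z_{j+1}+O(D^j)\qquad(0\le j\le m-2).
\end{equation}

We claim that along a subsequence there are $y\in K_n$ with
\begin{equation}
y\to0,\qquad|y|\ll D^{-1},\qquad\Delta y\to1.
\end{equation}
If $D$ is bounded along a subsequence, this is Proposition 3(d). Otherwise $D\to\infty$, and we may assume that each ratio $|z_j|/D^j$, $1\le j\le m-1$, has a limit. Let $i$ be the largest index for which the limit is positive. It exists by the definition of $D$, and $i\le m-2$ because $z_{m-1}=0$. Put $y=z_{i-1}/z_i$, so that $|y|\ll D^{-1}$. By (11) and Proposition 3(c),
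\[
z_i+O(D^{i-1})=\Delta(yz_i)=z_i\Delta y+yz_{i+1}+O(D^{i-1}).
\]
Here $yz_{i+1}=o(D^i)$ by the choice of $i$. Division by $z_i$ gives $\Delta y\to1$, and (12) is proved.

Now let $x_n\in K_n$ be any sequence such that $x_n$ and $\Delta_nx_n$ are bounded. For $0\le j\le m-2$ we have $|y^jz_j|\ll1$ and $|y|^{j+1}D^j\to0$. Hence Proposition 3(c), (11) and (12) give
\[
\Delta(x_ny^{j+1}z_j)=x_n\left((j+1)y^jz_j+y^{j+1}z_{j+1}\right)+o(1).
\]
Multiply by $(-1)^j/(j+1)!$ and sum over $j$. The sum telescopes, and since $z_{m-1}=0$ we get
\[
\Delta\Bigl(x_n\sum_{j=0}^{m-2}\frac{(-1)^jy^{j+1}z_j}{(j+1)!}\Bigr)=x_nz_0+o(1).
\]
By Proposition 3(a), $\sigma_n(z_0x_n)\to0$ along our subsequence.

Fix $\nu$ and $x\in O_K$. By Propositions 5(b), 5(c) and 3(c), the sequence $x_n=g_n^{m-1}x$ is of the kind just considered. Moreover
\[
\xi_\nu^{m-1}x=\xi_n^{m-1}(x_n+\varepsilon_n),\qquad\varepsilon_n\in\widehat K,\quad|\varepsilon_n|\le p^{-d_\nu}.
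\]
Using (10) and passing to the limit, we find that $|\ell(\xi_\nu^{m-1}x)|\le p^{1-d_\nu}$. By continuity this holds for all $x\in O_{\widehat K}$. The set $\xi_\nu^{m-1}O_{\widehat K}=\xi^{m-1}O_{\widehat K}$ does not depend on $\nu$, and $d_\nu\to\infty$. So $\ell$ vanishes on it. $\Box$

2. Suppose now that $T^u$ is continuous on $K$ for some $u$. By Proposition 1(a),(c),
\begin{equation}
\|T^w|_K\|\le p^3\|T^u|_K\|,\qquad w\ge u.
\end{equation}
Thus we may take $u$ to be an integer, and all $T^w$ with $w\ge u$ extend to $\widehat K$. Below $w$ runs over the integers $w\ge u$, and implied constants do not depend on $w$. Define
\[
{\cal E}_m=\left\{x\in\widehat K:\ p^{(m-1)w}|x-T^wx|\to0\mbox{ as }w\to\infty\right\},
\]
\[
\|x\|_{(m)}=\max\Bigl\{|x|,\ \sup_wp^{(m-1)w}|x-T^wx|\Bigr\}.
\]
With this norm ${\cal E}_m$ is a Banach space.

\begin{teo}
Let $K$ be deeply ramified, and let $T^u$ be continuous on $K$. For each $m\ge2$ the map $\theta$ is a topological isomorphism of the closure of $K$ in $B_m$ onto ${\cal E}_m$. This closure is a field, and it differs from $B_m(K)$. The closure of $K$ in $\BdR$ is identified by $\theta$ with the field $\bigcap_m{\cal E}_m$.
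\end{teo}

{\it Proof.} We show that the norms $\|\cdot\|_m$ and $\|\cdot\|_{(m)}$ are equivalent on $K$. An element $y\in K^{(w)}$ lies in some $K_n^{(w)}$, whose different has valuation at most $w+1$. By (9), $\|y\|_m\ll p^{(m-1)w}|y|$. Applying this to the terms of the finite sum
\[
x=T^ux+\sum_{w\ge u}(T^{w+1}x-T^wx),\qquad x\in K,
\]
we obtain $\|x\|_m\ll\|x\|_{(m)}$.

For the opposite inequality let $x\in M=K_n$. In $R_m$ write
\[
\iota(x)=f+P^{m-1}g,\qquad\deg f<(m-1)e,\quad\deg g<e.
\]
Then $f(\pi)=x$, and $\|g\|\ll\|x\|_m$ by Proposition 5(a). The equation ${\cal D}\iota(x)=0$ says that $f'+(m-1)P^{m-2}P'g$ is divisible by $P^{m-1}$. Hence $f'=P^{m-2}h$, where $h$ is the remainder of $-(m-1)P'g$ modulo $P$. In particular
\begin{equation}
\|h\|\ll p^{-d}\|x\|_m.
\end{equation}

Fix $w$, put $r=r(w)$ and $N=N(w)$, and write $f(\pi+Y)=x+\sum_{j\ge1}f_jY^j$. On the disc $v(Y)\ge r$ the polynomial $P(\pi+Y)$ has Gauss norm $p^{-w-1}$, by (2). The Gauss norm of $h(\pi+Y)$ there is at most $\|h\|$. Therefore
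\[
|jf_j|\,p^{-(j-1)r}\le p^{-(m-2)w}\|h\|.
\]
To the right of $r$ the slope of $\phi$ is at most $N$, so $r(w+1)\ge r+1/N$. Let $\gamma\in G^{w+1}$. Then $\gamma x=f(\gamma\pi)$ and $v(\gamma\pi-\pi)\ge r+1/N$. Since $|j|^{-1}p^{-j/N}\le jp^{-j/N}\le N$, we conclude that
\begin{equation}
|\gamma x-x|\le Np^{-(m-2)w}\|h\|.
\end{equation}
If $N=1$ then $\gamma x=x$. If $N>1$, the three parts of Proposition 1 give
\[
Np^{-d}\le p\,\|T^u|_K\|\,p^{-\delta(w)}\ll p^{-w}.
\]
In both cases (14) and (15) show that $|\gamma x-x|\ll p^{-(m-1)w}\|x\|_m$.

The elements $\gamma x$ are the conjugates of $x$ over $M^{(w+1)}$. By Ax's estimate [A], there is $y\in M^{(w+1)}$ with $|x-y|\le p^{p/(p-1)^2}\max_\gamma|\gamma x-x|$. As $x-T^{w+1}x=(1-T^{w+1})(x-y)$, it follows from (13) that
\[
|x-T^{w+1}x|\ll p^{-(m-1)w}\|x\|_m.
\]
Also $|x-T^ux|\ll|x|\le\|x\|_m$. Thus $\|x\|_{(m)}\ll\|x\|_m$.

Next, $K$ is dense in ${\cal E}_m$. Indeed, for $x\in{\cal E}_m$ the relations between the projections $T^w$ give
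\[
\|x-T^{w_0}x\|_{(m)}\le\sup_{w\ge w_0}p^{(m-1)w}|x-T^wx|\to0\qquad(w_0\to\infty).
\]
The element $T^{w_0}x$ belongs to the completion of $K^{(w_0)}$, on which $\|\cdot\|_{(m)}$ is equivalent to the absolute value. This proves the first assertion.

In particular $\theta$ is injective on the closure of $K$, which therefore does not contain the nonzero element $\xi$ of $B_m(K)$. Nonzero elements of the closure are units of $B_m$. Since inversion is continuous on these units, the closure is a field. The last assertion follows by passing to the projective limit. $\Box$

3. The two theorems cover all deeply ramified fields.

\begin{teo}
For a deeply ramified algebraic extension $K$ of $\Qp$ the following conditions are equivalent:\newline
(i) $K$ is dense in $(\BdR)^{G_K}$;\newline
(ii) $K$ is dense in $B_m(K)$ for some $m\ge2$;\newline
(iii) none of the normalized traces $T^u:K\to K^{(u)}$ is continuous;\newline
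(iv) the numbers $\kappa_n$ defined by (4) tend to zero.
\end{teo}

{\it Proof.} The ring $(\BdR)^{G_K}$ is the projective limit of the rings $B_m(K)$, with surjective transition maps. So (i) means density in every $B_m(K)$, and it implies (ii). The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(i) are Theorem 2, Proposition 2 and Theorem 1. $\Box$

{\bf Remarks.} 1. A field of finite conductor is dense in $(\BdR)^{G_K}$ by [IZ]. (The assumption made there that $K$ contains the maximal unramified extension is inessential; see [O].) Thus the closure of every algebraic extension of $\Qp$ in $\BdR$ is determined.

2. For $K_n=\Qp(p^{1/p^n})$ the leading term of $P_n=X^{p^n}-p$ gives $\kappa_n=1$. We recover the known failure of density for this Kummer tower, and Theorem 2 describes its closure.

\section{Galois Extensions}

1. For a Galois extension, condition (iii) can be expressed through the Galois group.

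\begin{teo}
Let $k$ be a finite extension of $\Qp$, and let $K/k$ be a Galois extension with group $\Gamma$. The field $K$ fails to be dense in $(\BdR)^{G_K}$ if and only if the upper ramification groups of $\Gamma$ with sufficiently large indices are all isomorphic to $\Zp$.
\end{teo}

{\it Proof.} For large $u$ we have $G^u\subset G_k$. The images $\Gamma(u)$ of these groups in $\Gamma$ are the upper ramification groups of $\Gamma$, up to an increasing change of index. If $K$ has finite conductor, then it is dense and $\Gamma(u)$ is eventually trivial. So assume that $K$ is deeply ramified. The groups $\Gamma(u)$ are then nontrivial with trivial intersection, hence infinite.

Suppose that $K$ is not dense. By Theorem 3 and (13), $T^u$ is continuous for some $u$ with $G^u\subset G_k$. We claim that each infinite closed subgroup $H$ of $\Gamma(u)$ contains some $\Gamma(w)$. If not, the fixed field $K^H$ is deeply ramified. For every open normal subgroup $U$ of $H$ there is then an integer $y$ of $K^U$ with $\sum_{h\in H/U}hy=p$. Since $T^u(hy)=T^uy$, we get $T^uy=p/[H:U]$. The indices $[H:U]$ are arbitrarily large powers of $p$, which contradicts the continuity of $T^u$.

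By a theorem of Zelmanov [Z], every infinite compact group has an infinite abelian subgroup. Let $H$ be an infinite closed abelian subgroup of $\Gamma(u)$. If $H$ were a torsion group, it would have finite exponent, so its elements of order dividing $p$ would form an infinite product of cyclic groups. Such a product has two infinite closed subgroups with trivial intersection, and this is incompatible with the claim. Therefore $H$ contains a copy of $\Zp$, which by the claim contains some $\Gamma(w)$. All later ramification groups are nontrivial closed subgroups of $\Zp$, and so are isomorphic to $\Zp$.

Conversely, let $G^u\subset G_k$ and $\Gamma(u)\cong\Zp$. Choose the fields $K_n$ Galois over $k$. Then $K_n$ is a cyclic extension of $M=K_n^{(u)}$. Let $e$ be the ramification index of $M/\Qp$. Since $G^u$ fixes $M$, for $w\ge u$ the group $G^w$ is the upper ramification group of $G_M$ with index $t_0+e(w-u)$, where $t_0\ge0$.

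The reciprocity map identifies the upper ramification groups of $K_n/M$ with the images of the higher unit groups $U^t$ of $M$. Moreover $(U^t)^p=U^{t+e}$ for integers $t>e/(p-1)$ ([S], Chapters XIV and XV). It follows that
\[
N_n(w+1)=\max\{1,N_n(w)/p\},\qquad w\ge u+2.
\]
Write $N_n(u+2)=p^a$. If $a\ge1$ then $N_n(u+1+a)=p$, and Proposition 1(b) gives $d_n\ge u+a-2$. In all cases $N_n(u+2)p^{-d_n}\le p^2$. By Proposition 1(a),(b), the map $T^{u+2}$ is continuous on $K$. So $K$ is not dense, by Theorem 3. $\Box$

\begin{cor}
A $p$-adic Lie extension $K/k$ is dense in $(\BdR)^{G_K}$ if and only if the dimension of its inertia group is different from one.
\end{cor}

{\it Proof.} By Sen's theorem [Se], the upper ramification groups form a base of open subgroups of the inertia group. They are eventually isomorphic to $\Zp$ exactly when that group has dimension one. $\Box$

For example, density holds for every Lubin--Tate tower over $k\ne\Qp$ and for the field $k(\mu_{p^\infty},\pi^{1/p^\infty})$, where $\pi$ is a prime element of $k$. It fails for every ramified $\Zp$-extension. By Theorem 4 and local class field theory, the maximal abelian extension of $k$ is dense if and only if $k\ne\Qp$.

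2. We end with a consequence for Bloch--Kato groups. Let $V$ be a de Rham representation of $G_k$ with a stable lattice $\Lambda$. Let $V_0$ be the smallest subrepresentation such that the Hodge--Tate weights of $V/V_0$ are at most $0$, where $\Qp(1)$ has weight $1$. Put $\Lambda_0=\Lambda\cap V_0$. Ponsinet ([P2], Theorem 1.2.2 and Corollary 1.2.3) proved that if $K\supset k$ is deeply ramified and dense in $(\BdR)^{G_K}$, then
\begin{equation}
H^1_e(K,V/\Lambda)=\operatorname{Im}\left(H^1(K,V_0/\Lambda_0)\to H^1(K,V/\Lambda)\right).
\end{equation}
For weights at most $1$ no density assumption is needed [CG, P1]. For extensions containing the cyclotomic tower, the dual statement on universal norms is known up to a finite-dimensional error [B1, B2]. Combining Ponsinet's theorem with Theorem 3 and Corollary 1, we obtain the following.

\begin{cor}
Let $K\supset k$ be an algebraic extension on which none of the maps $T^u$ is continuous. Then (16) holds for every de Rham representation of $G_k$. This applies to every algebraic extension containing a $p$-adic Lie extension of $k$ whose inertia group has dimension at least two.
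\end{cor}

\end{document}
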